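# GAUSSIAN FLUCTUATIONS FOR DIMERS IN THREE AND MORE DIMENSIONS

Claude

*Autonomous unpublished manuscript*

Uniformly random dimer coverings are studied on a family of periodic bipartite graphs in dimension $d\ge3$: the alcove graph of the cubic reflection group, with every vertex taken $m$ times. The flux carried by the dimers is shown to converge to a multiple of divergence-free white noise and to have dipolar correlations, as the theory of the Coulomb phase predicts. The multiple is positive for all large $m$, and for $m\ge7$ when $d=3$. Reflection positivity in coordinate and diagonal mirrors identifies the covariance, and $d$ successive martingale approximations give normality. The cubic lattice itself is not covered.

**1. Introduction.** A perfect matching of a bipartite lattice determines a divergence-free flow, and the fluctuations of this flow are a central problem in the theory of dimers. For planar graphs they can be computed with determinants; see Kenyon (2001) and Kenyon, Okounkov and Sheffield (2006). In three dimensions Huse, Krauth, Moessner and Sondhi (2003) predicted a *Coulomb phase*, in which the flow is Gaussian on large scales and has the correlations of a dipole field; see also Henley (2010). Rigorous work has addressed other aspects of this picture. Salmhofer and Seiler (1991) and Taggi (2022) proved long-range order for monomers, and Quitmann and Taggi (2023) found macroscopic double dimer loops. Chandgotia, Sheffield and Wolfram (2023) obtained a large deviation principle for the flow on $\mathbb Z^3$. Here the predicted Gaussian limit is proved for an explicit family of graphs. To my knowledge, it was not previously known for any dimer model in dimension three or more.

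The graphs are defined as follows. Fix $d\ge3$, and call the hyperplanes $x_i\in\frac12\mathbb Z$ and $x_i\pm x_j\in\mathbb Z$, $i\neq j$, *mirrors*. They cut $\mathbb R^d$ into *alcoves*, the images of $\{0<x_1<\dots<x_d<\frac12\}$ under reflections. Let $G_1$ be the graph in which two alcoves are adjacent if they share a facet. It is vertex transitive, has degree $d+1$, and is bipartite, with colors $\sigma_a=\pm1$ that every reflection interchanges. For $d=3$ it is the skeleton of the omnitruncated cubic honeycomb. Form $G_m$ by replacing each vertex by $m$ copies and each edge by a complete bipartite graph.

For a matching of $G_m$, let $n_e$ be the number of dimers over the edge $e$ of $G_1$, and let $\ell_a=m-\sum_{e\ni a}n_e$ be the number of uncovered copies of $a$. If each uncovered vertex has weight $z>0$, then in a finite region the law of $(n_e)$ is proportional to
$$\prod_e\frac1{n_e!}\prod_a\frac{z^{\ell_a}}{\ell_a!}.\tag{1}$$
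On any graph of bounded degree, the monomer–dimer model with $z>0$ has a unique Gibbs measure, and its correlations decay exponentially [Heilmann and Lieb (1972), van den Berg (1999)]. Let $\mu_z$ be this measure for $G_m$, and let $\mu$ be any weak limit point of $\mu_z$ as $z\downarrow0$. Expectations are written $E_z$ and $E$, and limits in $z$ are taken along a sequence defining $\mu$. By Corollary 1, $\mu$ is carried by perfect matchings. It is thus a Gibbs measure for the uniform dimer model on $G_m$.

Let $\theta$ be the reflection in a mirror, and let $\mathcal F^\pm$ be generated by the $n_e$ for edges with at least one end on the $\pm$ side. Given the $n_e$ that cross the mirror, the two sides are monomer–dimer systems. They are mirror images, and each has a unique Gibbs measure. So, for bounded $\mathcal F^+$-measurable $F$ and $G$,
$$E_z[F\,\theta G]=E_z\big[E_z(F|\mathcal F^-)\,E_z(G|\mathcal F^-)\big].\tag{2}$$
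In particular, $\mu_z$ and its limit $\mu$ are reflection positive:
$$E[F\,\theta F]\ge0.\tag{3}$$

The unit cube centered at $x\in\mathbb Z^d$ is called the *cell* $x$. It contains $N=2^dd!$ alcoves, half of each color. Define the *flux* $J=(J_1,\dots,J_d)$ by
$$J_i(x)=\sum\sigma_an_{ab},$$
where the sum is over edges from an alcove $a$ in the cell $x$ to an alcove $b$ in the cell $x+e_i$. Then $J$ is a bounded stationary flow on $\mathbb Z^d$, and it is divergence-free under $\mu$. A reflection carries $J$ to the negative of its mirror image, so $J$ has mean zero. For a Schwartz vector field $f$, let
$$X_L(f)=L^{-d/2}\sum_xf(x/L)\cdot J(x).$$
Finally, let $P$ be the projection of $L^2(\mathbb R^d;\mathbb R^d)$ onto divergence-free fields. Its symbol is $P(k)=I-kk^T/|k|^2$.

The main result is that there is a constant $K\geq 0$ for which
$$X_L(f)\Rightarrow\mathcal N(0,K\|Pf\|^2)\tag{4}$$
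for every $f$, and that $K>0$ when $m$ is large. Section 2 contains the estimates on monomers. The covariance and the positivity of $K$ are treated in Section 3, and (4) is proved in Section 4.

Several of the tools have earlier sources. Reflection positivity and infrared bounds are developed in Fröhlich, Simon and Spencer (1976) and Fröhlich, Israel, Lieb and Simon (1978). Section 2 adapts the bound of Salmhofer and Seiler (1991) to a setting with nonperpendicular mirrors. Aizenman and Duminil-Copin (2021) use spectral representations in coordinate and diagonal directions for spin systems. Spectral methods have recently given Gaussian limits for planar height functions, in Duminil-Copin, Kozlowski, Lammers and Manolescu (2026) and OpenAI (2026). Section 4 uses Gordin's (1969) martingale method, with triangular arrays as in Wu and Woodroofe (2004) and reversibility as in Kipnis and Varadhan (1986).

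**2. An infrared bound.** Below, $C$ denotes a constant that may change from line to line and does not depend on $z$. Wave vectors lie in $[-\pi,\pi]^d$. Let $\rho=E_z\ell_a$, and let
$$\gamma(a,b)=z^{-2}\big[\rho\,\mathbf 1_{\{a=b\}}-\sigma_a\sigma_b\operatorname{Cov}_z(\ell_a,\ell_b)\big].$$
Write $\Gamma(x)$ for the sum of $\gamma(a,b)$ over $a$ in the cell $0$ and $b$ in the cell $x$.

LEMMA 1. *The kernel $\gamma$ is nonnegative. If $F$ is a local function with translates $F_x$, then there is an $R$, independent of $z$, for which*
$$|\operatorname{Cov}_z(F,F_x)|\le C\sum_{|y-x|\le R}\Gamma(y),\qquad |x|>R.$$

PROOF. It suffices to work in a finite subgraph of $G_m$. Let $Z$ be its partition function, and $Z(A)$ the partition function after the vertices of $A$ are deleted. The path identity of Heilmann and Lieb (1972) states that, for $u\ne v$,
$$Z(u)Z(v)-Z\,Z(u,v)=\sum_{\pi}(-1)^{|\pi|}Z(\pi)^2.$$
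Here $\pi$ runs over self-avoiding paths from $u$ to $v$, and $|\pi|$ is the number of edges. The graph is bipartite, and $u$ is uncovered with probability $zZ(u)/Z$. Hence
$$\gamma(a,b)=\sum_\pi [Z(\pi)/Z]^2,\tag{5}$$
summed over paths from a copy of $a$ to a copy of $b$, including paths with one vertex. This proves the first assertion.

Let $M$ and $M'$ be independent matchings. Their joint law is preserved by exchanging them on the components of $M\triangle M'$ that meet the support of $F$. So $|\operatorname{Cov}_z(F,F_x)|$ is at most a constant times the probability that one component meets both supports. Such a component contains an alternating path $\pi$ between the supports.

Let $\pi'$ and $\pi''$ be the subpaths covered by the odd and the even edges of $\pi$. Each differs from $\pi$ only by end vertices. The probability that $\pi$ alternates is at most
$$2Z(\pi')Z(\pi'')/Z^2\le[Z(\pi')^2+Z(\pi'')^2]/Z^2.$$
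Now sum over $\pi$ and use (5). □

LEMMA 2. *If $\Delta$ is a square summable flow on $G_1$ with divergence $w$, then*
$$\langle w,\gamma w\rangle\le\|\Delta\|^2.\tag{6}$$
*Consequently, $\widehat\Gamma(k)\le C/|k|^2$.*

PROOF. Fix $z$. The supremum $\beta$ of $\langle w,\gamma w\rangle/\|\Delta\|^2$ is finite, since $\gamma$ decays exponentially, and it may be taken over finitely supported flows. Orient each edge away from its end with $\sigma=1$. Then $w=\sigma v$, where $v_a=\sum_{e\ni a}\Delta_e$.

Fix a mirror and a large finite region symmetric about it. Let $Z[u]$ be the sum of (1) with $z$ replaced by $z+iu_a$ at each $a$. Equivalently, $Z[u]$ is the coefficient of $\prod_a\phi_a^m$ in
$$\exp\Big\{\sum_{ab}\phi_a\phi_b+\sum_a(z+iu_a)\phi_a\Big\}.$$
Write $\Delta=\Delta^-+\Delta^0+\Delta^+$, where $\Delta^0$ is the part crossing the mirror, and decompose $v$ accordingly.

On each crossing edge, $e^{\phi_a\phi_b}$ is the bilinear pairing of the sequences $(\phi_a^n/\sqrt{n!})_n$ and $(\phi_b^n/\sqrt{n!})_n$. Extracting coefficients on each side therefore gives
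$$Z[v^-+v^+]=\sum_n\psi_-(n)\psi_+(n),\qquad\|\psi_\pm\|^2=Z[v^\pm-\theta v^\pm].$$
Insert the unitary operator $\exp\{i\Delta_e(\mathsf a+\mathsf a^*)\}$ into the pairing on $e=ab$, where $\mathsf a$ is the oscillator annihilation operator. This operator equals $e^{-\Delta_e^2/2}e^{i\Delta_e\mathsf a^*}e^{i\Delta_e\mathsf a}$. It thus changes $e^{\phi_a\phi_b}$ into
$$\exp\{\phi_a\phi_b+i\Delta_e(\phi_a+\phi_b)-\Delta_e^2/2\}.$$
By the Cauchy–Schwarz inequality,
$$e^{-\|\Delta^0\|^2}|Z[v]|^2\le Z[v^+-\theta v^+]\,Z[v^--\theta v^-].$$

In the finite region, $\log|Z[tv]/Z[0]|=\frac12t^2\langle w,\gamma w\rangle+O(t^3)$. Moreover, $\sigma(v^\pm-\theta v^\pm)$ is the divergence of $\Delta^\pm$ together with its mirror image. Compare the terms of order $t^2$ and then let the region increase. The result is
$$\langle w,\gamma w\rangle-\|\Delta^0\|^2\le\beta\big(\|\Delta^-\|^2+\|\Delta^+\|^2\big).$$
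That is, the form $\mathcal Q(\Delta)=\beta\|\Delta\|^2-\langle w,\gamma w\rangle$ satisfies $\mathcal Q(\Delta)\ge(\beta-1)\|\Delta^0\|^2$ for every mirror.

Suppose that $\beta>1$. Every edge crosses a mirror, and a box of side $R$ meets $O(R)$ mirrors. So $\mathcal Q(\Delta)\ge(\beta-1)\|\Delta\|^2/(CR)$ for flows supported in such a box. Choose a smooth partition $\sum_j\chi_j^2=1$ at scale $R$, with $\sum_j|\chi_j(x)-\chi_j(y)|^2\le C|x-y|^2/R^2$. Since the kernel of $\mathcal Q$ decays exponentially,
$$\frac{\beta-1}{CR}\|\Delta\|^2\le\sum_j\mathcal Q(\chi_j\Delta)\le\mathcal Q(\Delta)+\frac{C_z}{R^2}\|\Delta\|^2.$$
For large $R$, this contradicts $\inf\mathcal Q(\Delta)/\|\Delta\|^2=0$. So (6) holds.

For the last assertion, take $w$ constant on cells. A flow on $\mathbb Z^d$ may be sent through one edge of each cell face and redistributed inside the cells. This multiplies its energy by at most a constant, so $\Gamma$ is bounded as a quadratic form by a multiple of the Green function of $\mathbb Z^d$. □

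Let $h$ be the expected number of visits of simple random walk on $G_1$ to its starting point, counting time $0$. It is finite because $d\ge3$.

COROLLARY 1. *For every $z>0$,*
$$m-\rho-(2h-1)\le(d+1)\rho^2/z^2\le m.\tag{7}$$
*The measure $\mu$ is carried by perfect matchings and is ergodic under every nonzero translation in $\mathbb Z^d$.*

PROOF. By (1), $E_zn_{ab}=z^{-2}E_z\ell_a\ell_b=\rho^2/z^2+\gamma(a,b)$ for neighbors $a$ and $b$. Summing over $b$ gives
$$m-\rho=(d+1)\rho^2/z^2+\sum_{b\sim a}\gamma(a,b).$$
Let $\mathcal G$ be the inverse of the graph Laplacian of $G_1$. Apply (6) to the electric current with divergence $\delta_a+\delta_b$. Since $\gamma\ge0$, this gives $\gamma(a,b)\le\mathcal G(a,a)+\mathcal G(a,b)$. The sum of the right side over $b\sim a$ is $h+(h-1)$, which proves (7). In particular, $\rho\to0$.

Let $F$ be local and $x\ne0$, and let $A_n$ be a neighborhood of $\{x,2x,\dots,nx\}$ of suitable fixed radius. Lemmas 1 and 2 give
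$$\operatorname{Var}_z\sum_{r=1}^nF_{rx}\le Cn+C\int|\widehat{\mathbf 1}_{A_n}(k)|^2|k|^{-2}\,dk.$$
The right side does not depend on $z$ and is $o(n^2)$ by dominated convergence. Ergodicity follows. □

**3. Covariances.** Let $c(x)=E[J(0)J(x)^T]$. The next lemma uses only (3), symmetry and the boundedness of $J$. So it holds for each $\mu_z$ too, with the same constants.

LEMMA 3. *The field $J$ has a bounded spectral density $S$, which is smooth away from $0$. Moreover,*
$$|\nabla S(k)|\le C|k|^{-1},\qquad|c(x)|\le C|x|^{-d},\qquad|c(x+e_i)-c(x)|\le C|x|^{-d-1}.\tag{8}$$
*If $t\in\mathbb R^d$ and $t\perp e_i$, then $t\cdot S(k)t$ is a nondecreasing function of $|k_i|$. The densities $S_z$ for $\mu_z$ converge to $S$ at each $k\ne0$.*

PROOF. Let $\alpha$ be one of the vectors $\pm e_i$ or $\pm e_i\pm e_j$, and choose a mirror normal to it. On functions of the side to which $\alpha$ points, $\langle F,G\rangle=E[G\,\theta F]$ is positive semidefinite. Translation by $\alpha$ induces a symmetric operator $T$. It is a contraction, by iterating the Cauchy–Schwarz inequality. It is nonnegative by (3) for the next parallel mirror, which is at distance $|\alpha|/2$. Hence $\|T^r(1-T)^n\|\le(n/r)^n$.

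Let $B(r)=\sup_{|x|\ge r}|c(x)|$, and let $\nabla_\alpha$ denote the difference in direction $\alpha$. Suppose that $|x|$ is large and $\alpha\cdot x\ge\|x\|_\infty/2$, and place the mirror about halfway between $0$ and $x$. Each entry of $c(x)$ is then $\langle F,T^rG\rangle$, where $r$ has order $|x|$ and $F,G$ are components of $\pm J$ at distance of order $|x|$ from the mirror. Up to sign, $\langle F,F\rangle$ and $\langle G,G\rangle$ are themselves entries of $c$. So there is a $\delta>0$ for which
$$|\nabla_\alpha^nc(x)|\le C_n|x|^{-n}B(\delta|x|).\tag{9}$$

If $|x_i|=\|x\|_\infty$, then $\pm e_i$ and the vectors $\pm e_i\pm e_j$, $j\ne i$, with suitable signs, form a basis of $\mathbb Z^d$ satisfying $\alpha\cdot x\ge\|x\|_\infty$. Thus (9) holds for a whole basis on a ball about $x$ with radius proportional to $|x|$.

Take a smooth partition of unity subordinate to such balls, with boundedly many functions $\chi$ at each dyadic scale $R$. For each $k$, some $\alpha$ in each basis has $|1-e^{i\alpha\cdot k}|\ge|k|/C$. Summation by parts gives, with a smaller $\delta$,
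$$|\nabla^j\widehat{\chi c}(k)|\le C_{j,n}R^{d+j}B(\delta R)\min\{1,(R|k|)^{-n}\}.\tag{10}$$
Since $B$ is bounded, the spectral measure has a smooth density away from $0$, with bounds that are uniform in $z$. The convergence of $S_z(k)$ follows by dominated convergence.

Next let $t\perp e_i$, let $Y_0$ be a finite real linear combination of the $t\cdot J(x)$ with $x_i=0$, and let $Y_r$ be its translate by $re_i$. Reflection in $x_i=-\frac12$ sends $Y_0$ to $-Y_{-1}$. So
$$EY_0Y_r=-\int_{[0,1]}\lambda^{r-1}\nu(d\lambda),\qquad r\ge1,$$
for a positive measure $\nu$. These covariances are summable, because variances of partial sums are nonnegative. The spectral density of $(Y_r)$ is therefore
$$EY_0^2-2\int\frac{\cos q-\lambda}{1-2\lambda\cos q+\lambda^2}\,\nu(d\lambda),$$
which is nondecreasing in $|q|$.

Since $Y_0$ is arbitrary, the asserted monotonicity follows, and the spectral measure of $J$ has no atom at $0$. For $j\ne i$, $S_{jj}(k)$ is at most its value at $k_i=\pi$. Hence $S$ is bounded.

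Now average $c$ with Fejér weights over a box of side $\varepsilon r$ about $x$, where $|x|\ge r$. The average is $O((\varepsilon r)^{-d})$, since $S$ is bounded. By (9), it differs from $c(x)$ by at most $C\varepsilon B(\delta r)$. So
$$B(r)\le C(\varepsilon r)^{-d}+C\varepsilon B(\delta r).$$
Choosing $C\varepsilon<\delta^d/2$ and iterating gives $B(r)\le Cr^{-d}$. Substitution in (9) and (10) proves (8). □

In particular,
$$E\Big[\sum_xu(x)\cdot J(x)\Big]^2\le C\sum_x|u(x)|^2.\tag{11}$$
By monotonicity, the limit
$$K=\lim_{q\downarrow0}S_{11}(qe_2)$$
exists. By symmetry, any two distinct indices give the same value.

THEOREM 1. *$S(k)-KP(k)\to0$ as $k\to0$.*

PROOF. By (8), the functions $S(\cdot/L)$ are relatively compact for locally uniform convergence on $\mathbb R^d\setminus\{0\}$. Let $\Sigma$ be a limit point as $L\to\infty$. It is bounded, continuous, real and positive semidefinite, and it is covariant under the symmetries of the cube. Also $\Sigma(k)k=0$, because $J$ is divergence-free.

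By the definition of $K$, $\Sigma=KP$ on the coordinate axes. Lemma 3 shows that, for $t\perp e_i$,
$$t\cdot\Sigma(k)t\ \text{ is nondecreasing in }|k_i|\text{ and is at most }K|t|^2.\tag{12}$$
For the upper bound, increase the $i$th coordinate of $k/L$ to a fixed $q$, let $L\to\infty$, and then let $q\downarrow0$. If $K=0$, then (12) gives $\Sigma=0$. So suppose that $K>0$.

On the plane spanned by $e_1$ and $e_2$, the corresponding $2\times2$ block of $\Sigma$ is $u(k)$ times that of $P(k)$, for a scalar $u$. Let $n$ be either $e_1$ or $(e_1+e_2)/\sqrt2$, and let $n'$ be a unit vector perpendicular to $n$ in this plane. For $p\ne0$, put
$$s(q)=n\cdot\Sigma(qn+pn')n=\frac{p^2\,u(qn+pn')}{q^2+p^2}.$$

Apply (3) to $X_L(f)$ with $f(x)=a(n\cdot x)g(x_\perp)n$, where $x_\perp$ is the projection of $x$ on $n^\perp$ and $a\in C_c^\infty(0,\infty)$. Pass to the limit and let $|\widehat g|^2$ concentrate at $\pm pn'$. It follows that the kernel $\widehat s(y+y')$ is positive semidefinite on $(0,\infty)$.

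A continuous function with this property is the two-sided Laplace transform of a positive measure [Widder (1941), Chapter VI]. As $\widehat s$ is even and bounded and vanishes at infinity,
$$s(q)=\int_{(0,\infty)}\frac{\lambda\,\nu(d\lambda)}{q^2+\lambda^2}$$
for a finite positive measure $\nu$. Here $\nu\ne0$, because the line $qn+pn'$ meets a coordinate axis. Differentiating twice and using the Cauchy–Schwarz inequality shows that $1/s$ is a concave function of $q^2$. Therefore so is
$$D(q^2)=(q^2+p^2)\Big[\frac1{u(qn+pn')}-\frac1K\Big].$$

First take $n=e_1$. Then $D(0)=0$. The bound $\Sigma_{22}\le K$ gives $\liminf_{q\to\infty}D(q^2)/q^2\ge0$. Concavity now implies $D\ge0$, so that $u\le K$ throughout the plane.

Next take $n=(e_1+e_2)/\sqrt2$. Now $D$ is concave and nonnegative on $[0,\infty)$. It vanishes at the interior point $q^2=p^2$, where the line meets an axis. Hence $D\equiv0$ and $u\equiv K$.

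For $k$ in the same plane and $t\perp e_1,e_2$, the upper bound in (12) is attained at $k_1=0$, and hence for all $k_1$. The mixed entries vanish by symmetry. Thus $\Sigma(k)=KP(k)$ whenever $k$ has at most two nonzero coordinates.

Proceed by induction on the number of nonzero coordinates. Suppose that $k$ has at least three, that $k_i\ne0$ and that $t\perp k,e_i$. The upper bound in (12) is attained at $k-k_ie_i$, and hence at $k$. So the quadratic form $t\cdot\Sigma(k)t-K|t|^2$ vanishes on three distinct hyperplanes of $k^\perp$. It must then vanish on $k^\perp$. □

COROLLARY 2. *For Schwartz fields $f$, $EX_L(f)^2\to K\|Pf\|^2$. If $\omega_d$ denotes the area of the unit sphere in $\mathbb R^d$, then*
$$E[J_i(0)J_j(x)]=\frac{K}{\omega_d|x|^d}\Big(d\,\frac{x_ix_j}{|x|^2}-\delta_{ij}\Big)+o(|x|^{-d}).$$

PROOF. The first assertion follows from Theorem 1 and the boundedness of $S$. It shows that $L^dc(L\,\cdot)$ converges as a distribution to the kernel of $KP$. Away from the origin this kernel is the displayed dipole field, and (8) makes the convergence locally uniform there. □

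THEOREM 2. *If $m>2h-1$, then $K>0$.*

PROOF. For $z>0$, $S_z$ is continuous everywhere, and $S_z(0)=K_zI$ by symmetry. By Lemma 3, $(S_z)_{11}(qe_2)\ge K_z$. Letting $z\to0$ and then $q\to0$ gives $K\ge\liminf K_z$.

Under $\mu_z$, the divergence of $J$ at $x$ is $-\sum\sigma_a\ell_a$, summed over the cell $x$. Its spectral density is $N\rho-z^2\widehat\Gamma(k)$. Computed from $S_z$, the same density is $K_z|k|^2+o(|k|^2)$ as $k\to0$. In particular it vanishes at $0$. Since $\Gamma\ge0$,
$$N\rho-z^2\widehat\Gamma(k)=z^2\sum_x\Gamma(x)(1-\cos k\cdot x)\le\frac{z^2}2\sum_x\Gamma(x)(k\cdot x)^2=K_z|k|^2.$$
By Lemma 2, therefore, $K_z|k|^2\ge N\rho-Cz^2/|k|^2$.

By (7), $\rho/z$ is bounded away from zero as $z\to0$. So one may take $|k|^2=2Cz^2/(N\rho)$ for small $z$. This gives $K_z\ge N^2\rho^2/(4Cz^2)$, which is bounded away from zero. □

EXAMPLE 1 (Three dimensions). If $d=3$, then $h<4$, so that $K>0$ for all $m\ge7$. To see this, recall that $h/4$ is the least energy of a unit flow from an alcove to infinity.

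The coordinate mirrors cut space into cubes of side $\frac12$. The six alcoves in such a cube form a hexagon in $G_1$, and adjacent cubes are joined by two edges. Let $F$ be the unit electric current from the origin on the cubic lattice of these cubes. Its energy is $R_3<0.253$ [Watson (1939)]. Send $F/2$ through each of the two edges, at a cost of $R_3/2$.

Each alcove touches two faces of its cube. So the squared imbalances in a hexagon add up to at most the sum of $F^2$ over the six faces. The Laplacian of a hexagon has spectral gap $1$. The imbalances away from the origin can therefore be removed at total cost at most $2R_3-\frac16$. Spreading a unit source uniformly over the hexagon at the origin costs $\frac{35}{72}$. The total is at most $\frac52R_3+\frac{23}{72}<1$.

**4. Asymptotic normality.** Call a family of centered random variables $A_L$ *asymptotically normal* if it is bounded in $L^2$ and
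$$Ee^{itA_L}-\exp(-t^2EA_L^2/2)\to0$$
for every $t$. The squares $A_L^2$ are then uniformly integrable along any sequence $L\to\infty$. A family is asymptotically normal if it can be approximated arbitrarily well, in the seminorm $\limsup_L\|\cdot\|_2$, by asymptotically normal families.

The first lemma expresses the error of a martingale approximation through covariances alone. Let $H_0,\dots,H_n$ be parallel mirrors, ordered from left to right, with reflections $\theta_b$. Let $\mathcal F_b$ be the $\sigma$-field $\mathcal F^-$ to the left of $H_b$. Suppose that $W_b$ is bounded and is measurable both to the left of $H_b$ and to the right of $H_{b-1}$. Put $A=W_1+\dots+W_n$.

LEMMA 4. *Under $\mu_z$, the martingale differences $D_b=E_z(A|\mathcal F_b)-E_z(A|\mathcal F_{b-1})$ satisfy*
$$\|E_z(A|\mathcal F_0)\|^2+\sum_b\|D_b-W_b\|^2=2\sum_bE_z\big[W_b\,\theta_{b-1}(W_b+\dots+W_n)\big].\tag{13}$$

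PROOF. Let $R_b=E_z(W_{b+1}+\dots+W_n|\mathcal F_b)$. Then $D_b-W_b=R_b-R_{b-1}$ and $E_z(W_b+R_b|\mathcal F_{b-1})=R_{b-1}$. So
$$\|D_b-W_b\|^2=\|R_b\|^2-\|R_{b-1}\|^2+2E_zW_bR_{b-1}.$$
Sum over $b$, note that $R_n=0$, and apply (2). □

Fix a coordinate $j$, and let $\theta$ now denote reflection in $x_j=-\frac12$. For each $L$, let $\mathbf Y_0$ be a vector of fixed length whose components are absolutely convergent linear combinations of the $J_i(x)$ with $x_j=0$. Let $\mathbf Y_r$ be its translate by $re_j$. For a component $Y$ and $r\geq0$, put
$$\kappa_L(r)=E[Y_r\,\theta Y_0].$$
This equals $\langle Y_0,T^rY_0\rangle$ in the notation of Lemma 3. So it is a nonnegative quadratic form in $Y_0$ and is nonincreasing in $r$.

LEMMA 5. *Suppose that the following conditions hold.*

(i) *The $|\mathbf Y_0|^2$ are uniformly integrable, and for every $\tau$ the block sums $\mathbf Z_b=\sum_{(b-1)\tau\le r<b\tau}\mathbf Y_r$ satisfy*
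$$\lim_{R\to\infty}\limsup_{L\to\infty}E\Big|\frac1R\sum_{b=1}^R\mathbf Z_b\mathbf Z_b^T-E\mathbf Z_1\mathbf Z_1^T\Big|=0.$$

(ii) *For each component and each $M<\infty$,*
$$\lim_{\tau\to\infty}\limsup_{L\to\infty}\sum_{\tau\le r\le ML}\kappa_L(r)=0.$$

*Then $A_L=L^{-1/2}\sum_r\mathbf a(r/L)\cdot\mathbf Y_r$ is asymptotically normal for every smooth $\mathbf a$ with compact support.*

PROOF. Divide the sum into blocks $W_b$ of $\tau$ consecutive terms, with the half-integer coordinate mirrors between them. For fixed $\tau$, condition (i) gives
$$E\Big|\sum_b(W_b^2-EW_b^2)\Big|\to0,\qquad E\max_bW_b^2\to0.\tag{14}$$
For the first limit, collect the blocks into groups of $R$ and replace $\mathbf a$ by a constant on each group. The second follows from uniform integrability.

Consider the contribution of one component of $\mathbf Y$. There are $O(L/\tau)$ blocks. So the right side of (13), evaluated under $\mu$, is bounded in absolute value by
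$$\frac C\tau\sum_{s=0}^{\tau-1}\ \sum_{s\le r\le ML}\kappa_L(r),$$
where $M$ depends on the support of $\mathbf a$. By (ii), this tends to zero as $L\to\infty$ and then $\tau\to\infty$. Choose $\tau=\tau_L\to\infty$ so slowly that this bound tends to zero and (14) remains true.

For each $L$, all the expectations just considered are integrals of continuous functions on the compact space of matchings. The same is true of $EA_L^2$ and $Ee^{itA_L}$. Given $t$, choose $z=z_L$ so small that passing from $\mu$ to $\mu_z$ changes each of them by $o(1)$.

Apply Lemma 4 to each component and add. Under $\mu_{z_L}$, the result is
$$\Big\|A_L-\sum_bD_b\Big\|\to0,\qquad\sum_b\|D_b-W_b\|^2\to0.$$
With (14), this gives $\sum_bD_b^2-EA_L^2\to0$ in probability and $E_{z_L}\max_bD_b^2\to0$. By McLeish (1974), a martingale difference array with $\sum_bD_b^2\to s^2$ in probability and $\max_b|D_b|\to0$ in $L^2$ has sums converging to $\mathcal N(0,s^2)$. Apply this along subsequences on which $EA_L^2$ converges. □

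THEOREM 3. *Relation (4) holds for every $d\ge3$, every $m\ge1$ and every Schwartz vector field $f$. Thus the finite-dimensional distributions of $X_L$ converge to those of $\sqrt K$ times divergence-free white noise.*

PROOF. It will be shown, by induction on $j=1,\dots,d$, that every finite linear combination of sums
$$L^{-j/2}\sum_{y\in\mathbb Z^j}u(y/L)\,J_i(y,w),\qquad w\in\mathbb Z^{d-j},\tag{15}$$
with $u$ a Schwartz function on $\mathbb R^j$, is asymptotically normal. The case $j=d$ and Corollary 2 then give the theorem. At each stage Lemma 5 is applied in the direction $e_j$, and the components of $\mathbf Y_r$ are sums of the form (15) in $j-1$ dimensions, or combinations of them.

*Condition* (i). For $j=1$, the vector $\mathbf Y_0$ is bounded and does not depend on $L$. So (i) follows from Corollary 1 and the ergodic theorem.

For $j>1$, pass to a subsequence on which all covariances of $(\mathbf Y_r)$ converge. By the induction hypothesis, its finite-dimensional distributions converge to those of a stationary Gaussian sequence, and products of two coordinates are uniformly integrable. By (11), the limit has a bounded spectral density, with a bound independent of the subsequence. Its covariances are therefore square summable, and the average in (i) has variance $O(1/R)$ in the limit.

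*The stages $j<d$.* By (11), it suffices to consider products $u(y)=g(y_1,\dots,y_{j-1})a(y_j)$ with $a\in C_c^\infty$. A component of $\mathbf Y_r$ is then
$$Y_r=L^{-(j-1)/2}\sum_{y\in\mathbb Z^{j-1}}g(y/L)J_i(y,r,w).$$
Integrating $S_{ii}$ over its last $d-j\ge1$ variables gives a function that is continuous everywhere, by Lemma 3 and bounded convergence. So the spectral densities of $(Y_r)$ are continuous and converge uniformly as $L\to\infty$.

For $r\ge1$, the covariances $EY_0Y_r$ have a fixed sign by (3): nonnegative if $i=j$, and nonpositive otherwise. By Fejér's theorem they are summable, and their sum over all integers $r$ is the spectral density at $0$. The same holds for their limits. They thus converge in $\ell^1$, by Scheffé's lemma. Since $\theta Y_0=Y_{-2}$ if $i=j$ and $\theta Y_0=-Y_{-1}$ otherwise, (ii) follows.

*The stage $j=d$.* Here the test fields must be chosen with care. Write points as $(y,x_d)$, wave vectors as $(p,q)$, and vectors as $g=(g',g_d)$. Call a real field $g:\mathbb R^{d-1}\to\mathbb R^d$ *admissible* if $\widehat g$ is smooth, has compact support away from $0$, and satisfies
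$$ip\cdot\widehat g{}'(p)+|p|\,\widehat g_d(p)=0.\tag{16}$$

Finite sums of products $a(x_d)g(y)$, with $a\in C_c^\infty$ and $g$ admissible, are dense among the $L^2$ fields that satisfy (16) for almost every $(p,q)$. Every $f\in L^2$ differs from such a field by a gradient. Indeed, add $\nabla\varphi$, where
$$\widehat\varphi(p,q)=\frac{ip\cdot\widehat f{}'+|p|\widehat f_d}{|p|(|p|-iq)},$$
and note that $\|\nabla\varphi\|\le\sqrt2\|f\|$. Since $P$ annihilates gradients, Corollary 2 reduces the theorem to finite sums of these products.

It remains to verify (ii) for
$$Y_r=L^{-(d-1)/2}\sum_yg(y/L)\cdot J(y,r)$$
with $g$ admissible. Fix $\varepsilon>0$. The ranges $r\ge\varepsilon L$ and $r<\varepsilon L$ are treated separately.

Let $a\ge0$ be smooth, with integral $1$ and support in $(0,\varepsilon/2)$, and let $f=a(x_d)g(y)$. Write $f-Pf=\nabla U$. For $x_d<0$, the Fourier transform of $U$ in $y$ is
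$$-\frac{e^{|p|x_d}}{2|p|}\big[ip\cdot\widehat g{}'+|p|\widehat g_d\big]\int e^{-|p|s}a(s)\,ds=0.$$
So $Pf$ vanishes on $\{x_d<0\}$ and is orthogonal to the mirror image of $f$. By Corollary 2 and (11),
$$\frac1L\sum_{r,s}a(r/L)a(s/L)\kappa_L(r+s)=E[X_L(f)\,\theta X_L(f)]\to0.$$
As $\kappa_L$ is nonincreasing, $\kappa_L(r)=o(1/L)$ uniformly for $r\ge\varepsilon L$. The range $\varepsilon L\le r\le ML$ therefore contributes $o(1)$ to (ii).

For the other range, write $Y=Y'+Y''$, corresponding to $g'$ and $g_d$. Then $\kappa_L\le2\kappa'_L+2\kappa_L''$. Since $J$ is divergence-free, $S_{dd}(p,q)\le C\min\{1,|p|^2/q^2\}$. The integral of this bound over $q$ is $O(|p|)$. Hence $\kappa_L''(r)\le E(Y_0'')^2\le C/L$, and $\kappa_L''$ contributes $O(\varepsilon)$.

Finally, let $v_L(n)=n^{-1}E(Y_1'+\dots+Y_n')^2$. Since $\kappa_L'(r-1)=-EY_0'Y_r'\ge0$,
$$v_L(n)=E(Y_0')^2-2\sum_{r\ge1}(1-r/n)_+\,\kappa_L'(r-1).$$
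It follows that
$$\sum_{\tau\le r\le n/2}\kappa_L'(r-1)\le v_L(\tau)-v_L(n),\qquad n\ge2\tau.\tag{17}$$
For fixed $\tau$, $v_L(\tau)$ converges to $\|g'\|^2$ times the Fejér mean of order $\tau$ of $S_{11}(qe_d)$ at $q=0$. This tends to $K\|g'\|^2$ as $\tau\to\infty$.

Take $n=2\lceil\varepsilon L\rceil$. By Corollary 2, extended to an indicator in $x_d$ by (11),
$$v_L(n)\to\frac K{2\varepsilon}\big\|P\big[\mathbf 1_{[0,2\varepsilon]}(x_d)\,(g'(y),0)\big]\big\|^2.$$
The gradient part of this field is weighted by $|p\cdot\widehat g{}'|^2/(|p|^2+q^2)$, and its relative contribution vanishes as $\varepsilon\to0$. So this limit also tends to $K\|g'\|^2$.

Thus the right side of (17) tends to zero as $L\to\infty$, then $\varepsilon\to0$, and then $\tau\to\infty$. This proves (ii) and completes the induction. □

REMARK 1. Theorems 1–3 establish a nondegenerate Coulomb limit for $G_m$ when $m>2h-1$, and in particular when $d=3$ and $m\ge7$. For smaller $m$ the limit theorem holds, but $K=0$ has not been excluded. The results apply to every limit point $\mu$; uniqueness of that limit point is not asserted. The argument does not settle the case of $\mathbb Z^d$. Its diagonal mirrors pass through vertices, so (3) is not available for them, and they are needed both in Lemma 3 and in Theorem 1.

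**REFERENCES**

Aizenman, M. and Duminil-Copin, H. (2021). Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. *Ann. of Math.* **194**.

Chandgotia, N., Sheffield, S. and Wolfram, C. (2023). Large deviations for the 3D dimer model. arXiv:2304.08468.

Duminil-Copin, H., Kozlowski, K. K., Lammers, P. and Manolescu, I. (2026). Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$. arXiv:2603.06268.

Fröhlich, J., Israel, R., Lieb, E. H. and Simon, B. (1978). Phase transitions and reflection positivity I. *Comm. Math. Phys.* **62**.

Fröhlich, J., Simon, B. and Spencer, T. (1976). Infrared bounds, phase transitions and continuous symmetry breaking. *Comm. Math. Phys.* **50**.

Gordin, M. I. (1969). The central limit theorem for stationary processes. *Soviet Math. Dokl.* **10**.

Heilmann, O. J. and Lieb, E. H. (1972). Theory of monomer-dimer systems. *Comm. Math. Phys.* **25**.

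Henley, C. L. (2010). The "Coulomb phase" in frustrated systems. *Annu. Rev. Condens. Matter Phys.* **1**.

Huse, D. A., Krauth, W., Moessner, R. and Sondhi, S. L. (2003). Coulomb and liquid dimer models in three dimensions. *Phys. Rev. Lett.* **91**.

Kenyon, R. (2001). Dominos and the Gaussian free field. *Ann. Probab.* **29**.

Kenyon, R., Okounkov, A. and Sheffield, S. (2006). Dimers and amoebae. *Ann. of Math.* **163**.

Kipnis, C. and Varadhan, S. R. S. (1986). Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. *Comm. Math. Phys.* **104**.

McLeish, D. L. (1974). Dependent central limit theorems and invariance principles. *Ann. Probab.* **2**.

OpenAI (2026). The Gaussian free field limit of integer Lipschitz heights with two-arc boundary data. Preprint, github.com/openai/math.

Quitmann, A. and Taggi, L. (2023). Macroscopic loops in the 3d double-dimer model. *Electron. Commun. Probab.* **28**.

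Salmhofer, M. and Seiler, E. (1991). Proof of chiral symmetry breaking in strongly coupled lattice gauge theory. *Comm. Math. Phys.* **139**.

Taggi, L. (2022). Uniformly positive correlations in the dimer model and macroscopic interacting self-avoiding walk in $\mathbb Z^d$, $d\ge3$. *Comm. Pure Appl. Math.* **75**.

van den Berg, J. (1999). On the absence of phase transition in the monomer-dimer model. In *Perplexing Problems in Probability*. Birkhäuser, Boston.

Watson, G. N. (1939). Three triple integrals. *Quart. J. Math.* **10**.

Widder, D. V. (1941). *The Laplace Transform*. Princeton Univ. Press.

Wu, W. B. and Woodroofe, M. (2004). Martingale approximations for sums of stationary processes. *Ann. Probab.* **32**.
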